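\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{subsubsection}
\newtheorem{introthm}{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{construction}[subsubsection]{Construction}
\newtheorem{remark}[subsubsection]{Remark}
\newtheorem{assumption}[subsubsection]{Assumption}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Spec}{\operatorname{Spec}}
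\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\ob}{\operatorname{ob}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}

\begin{document}
\title[Special cycles and multiple covers]{Special cycles and multiple covers on hyperk\"ahler varieties of arbitrary deformation type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I prove a multiple cover formula for the reduced Gromov--Witten invariants of every projective hyperk\"ahler manifold with $b_2\geq 5$. It holds in all genera and with all descendent insertions, away from a finite set of primes that depends only on the deformation type. The proof compares special divisors at a point where they meet in characteristic $p$, and identifies the difference of their virtual classes with the contribution of the inseparable stable maps.
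\end{abstract}

\maketitle

\section*{Introduction}

This paper uses the reduction modulo $p$ of special divisors to count curves in divisible classes on hyperk\"ahler varieties. In~\cite{Mad}, Madapusi compares the special cycles attached to a lattice and to a sublattice of index $p$, and deduces that the moduli spaces of polarized K3 surfaces are irreducible in every characteristic. He works on the `non-degenerate' loci of the two cycles. These are disjoint in characteristic $0$, but their closures meet in characteristic $p$. Here I use that meeting to compare Gromov--Witten invariants along them.

Let $X$ be a complex projective hyperk\"ahler manifold, and let $\Lambda$ be $H_2(X,\Z)$ modulo torsion, with its $\Q$-valued Beauville--Bogomolov form $q$. The group $G=\Spin(\Lambda_\Q)$ acts on the ring $H^*(X,\Q)$. The reduced Gromov--Witten invariants of a curve class $\beta$ are
\[
\langle\alpha;\gamma\rangle_\beta=\int_{[\overline{M}_{g,n}(X,\beta)]^{\red}}\alpha\cdot\mathrm{ev}^*\gamma .
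\]
Here $\gamma\in H^*(X)^{\otimes n}$, and $\alpha$ is a tautological class of codimension $\deg\alpha$ on the stack of prestable curves, for instance a monomial in descendent and Hodge classes. By deforming $X$, one defines these numbers for every non-zero $\beta\in\Lambda$; see \S\ref{subsec:monodromy}.

\begin{introthm}\label{thm:main}
Suppose that $b_2(X)\geq5$. There is an integer $N\geq1$, depending only on the deformation type of $X$, with the following property. Let $\beta\in\Lambda$ be primitive, let $m\geq1$ be prime to $N$, and let $a\geq1$ be prime to $m$. For each $k\mid m$, there exist a primitive class $\beta^{(k)}\in\Lambda$ and $\varphi_k\in G(\R)$ with
\[
\beta^{(k)}\equiv k\beta\pmod N\qquad\text{and}\qquad\varphi_k(k\beta)=\beta^{(k)}.
\]
For any such choices, and for all $g,n,\alpha,\gamma$, we have
\[
\langle\alpha;\gamma\rangle_{am\beta}=\sum_{k\mid m}\Bigl(\frac mk\Bigr)^{3g-3+n-\deg\alpha}\langle\alpha;\varphi_k\gamma\rangle_{a\beta^{(k)}}.
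\]
\end{introthm}

Thus the primitive invariants determine all those whose divisibility is prime to $N$. For classes of negative square, one obtains the Aspinwall--Morrison rule (Corollary~\ref{cor:negative}).

A formula of this shape was conjectured for K3 surfaces by Oberdieck and Pandharipande~\cite{OP1}, and for $K3^{[n]}$-type by Oberdieck~\cite{Ob1}. Cases of it were proved in~\cite{KMPS,PT,BB} for K3 surfaces and in~\cite{Ob2} for their Hilbert schemes. The preprint~\cite{OP2} derives the K3 case from a GW/PT correspondence in families. These arguments all use the geometry of a K3 surface. The one given here uses no model of $X$, so it applies equally to the generalized Kummer and O'Grady types, and to any type with $b_2\geq 5$ that is still undiscovered. On the other hand, it says nothing about multiplication by the primes dividing $N$, and I do not compute $N$.

Theorem~\ref{thm:main} comes from an identity of cycles in characteristic $p$. Let $p$ be odd, and let $W$ be the ring of Witt vectors of $\F=\overline{\F}_p$. Consider a family $\cX$ of symplectic varieties over $S=\Spec W[[x]]$, and a line bundle $L$ on its closed fiber. The locus over which $L^{p^r}$ deforms is a union of branches $\cD_0,\ldots,\cD_r$, where $L^{p^j}$ is the least power of $L$ that deforms over $\cD_j$. Let $e_j$ be the degree of $\cD_j$ over $W$. Let $\cM_i$ be the stack of stable maps to $\cX/S$ whose class is dual to $L^{p^i}$. For $j\leq i$, the reduced virtual class over the generic point of $\cD_j$ specializes to a cycle class $c_{i,j}$ on the closed fiber $\cM_{i,\F}$. Composing a stable map with the relative Frobenius of a curve gives a correspondence $\iota_*\Fr^*$ from $\cM_{r-1,\F}$ to $\cM_{r,\F}$.

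\begin{introthm}\label{thm:cycles}
Under Assumptions~\ref{assump:family} and~\ref{assump:slice}, we have
\[
\sum_{j=0}^{r-1}e_j\bigl(c_{r,j}-c_{r,r}-\iota_*\Fr^*c_{r-1,j}\bigr)=0
\]
in the rational Chow group of $\cM_{r,\F}$. In particular, for $r=1$, we have $c_{1,0}=c_{1,1}+\iota_*\Fr^*c_{0,0}$.
\end{introthm}

The idea is easiest to see when $r=1$. The class of $L^p$ is divisible on $\cD_0$ and is not divisible by $p$ on $\cD_1$. If there were a reduced virtual class over the union of these branches, their invariants would be equal. But the reduced class exists because the symplectic form defines a surjection from the obstruction space of a stable map $f$ onto a line, and this surjectivity fails exactly when $df=0$. So the difference is supported on the maps that factor through Frobenius. These are parameterized by the base change of $\cM_0$ along the Frobenius of the stack of curves. That morphism has degree $p^{3g-3+n}$ and multiplies $\alpha$ by $p^{\deg\alpha}$, which explains the exponent in Theorem~\ref{thm:main}.

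The proof runs as follows:
\begin{itemize}
\item Section~\ref{sec:divisors} describes the branches $\cD_j$, and uses crystalline cohomology to compare the obstruction to deforming a curve with the obstruction to deforming the dual line bundle. The comparison is made only along arcs, which is why no algebraic correspondence between curves and divisors is needed.
\item Section~\ref{sec:koszul} gives two ways of computing the class of a $2$-periodic Koszul complex.
\item Section~\ref{sec:maps} builds such a complex on a blow-up of a chart for $\cM_r$, and computes its class in both ways. This proves Theorem~\ref{thm:cycles}.
\item Section~\ref{sec:lattices} shows that finitely many varieties carry all curve classes up to monodromy, so that one integer $N$ serves for all of them. Section~\ref{sec:formula} then deduces Theorem~\ref{thm:main} by induction on the $p$-adic divisibility.
\end{itemize}

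Several ingredients are borrowed. The $\cD_j$ are special difference divisors, as in~\cite{Ter}. Localization by a cosection is due to Kiem and Li~\cite{KL}. The $2$-periodic complexes and the change of isotropic subbundle come from~\cite{PV,OT}, and the calculation along the inseparable locus is modeled on the $p$-fields of Chang and Li~\cite{CL}. Frobenius was related to the Aspinwall--Morrison factor, on the other side of mirror symmetry, in~\cite{KSV}.

\section*{Conventions}

\begin{enumerate}
\item $p$ is an odd prime, $\F=\overline{\F}_p$, $W=W(\F)$ and $K=W[1/p]$. A subscript $\F$ denotes the closed fiber.
\item The integers $g$ and $n$ are fixed, and $\fM$ is the stack of $n$-pointed prestable curves of genus $g$.
\item Chow groups $A_*$ and Grothendieck groups $G_0$ of coherent sheaves have rational coefficients. We filter $G_0$ by dimension of support, and identify the graded pieces with Chow groups~\cite[Chapters 18 and 20]{Ful}. To say that a class has \textbf{leading term} $c\in A_i$ means that it lies in the $i$-th step of the filtration and maps to $c$. For example, the Koszul complex of a section has the localized Euler class as its leading term.
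\item An \textbf{arc} is a map from the spectrum of a complete discrete valuation ring $V$ over $W$ with residue field $\F$. We write $t$ for a uniformizer and $v$ for the valuation. Membership in the integral closure of an ideal, near an $\F$-point, can be tested on the arcs centered at that point.
\end{enumerate}

\section{Special divisors and obstructions}\label{sec:divisors}

\subsection{The setup}

\begin{assumption}\label{assump:family}
$R$ is a power series ring over $W$, and $\cX\to\Spec R$ is smooth and projective with connected closed fiber $X_\F$. Moreover:
\begin{enumerate}
\item $\cX$ has a closed, non-degenerate relative $2$-form $\omega$.
\item Its Hodge cohomology is free over $R$, the Hodge--de Rham spectral sequence degenerates, and $h^{1,0}=h^{0,1}=0$, $h^{2,0}=h^{0,2}=1$.
\item For some polynomial $\kappa$ in its Chern classes, with coefficients in $\Z_{(p)}$, the pairing $(\xi,\eta)=\int\kappa\xi\eta$ on $H^2_{\dR}(\cX/R)$ is perfect.
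\end{enumerate}
We write $\Theta$ for the relative tangent bundle of $\cX$.
\end{assumption}

\begin{remark}\label{rem:equation}
The pairing is horizontal and $\Fil^1=\omega^\perp$, so that $(\,\cdot\,,\omega)$ identifies $H^2(\cO_\cX)$ with $R$. A line bundle on $X_\F$ has at most one deformation over a given quotient of $R$, and the locus over which it deforms is cut out by one equation $y$; see~\cite[\S1]{Del}. The obstruction to extending it from $R/(y)$ to $R/(y^2)$ generates $H^2(\cO_\cX)\otimes(y)/(y^2)$.
\end{remark}

\subsection{The branches of a special divisor}

\begin{assumption}\label{assump:slice}
$R=W[[x]]$ and $r\geq1$. The line bundle $L$ on $X_\F$ has deformation locus $x=0$, and $L^{p^r}$ does not deform over $\F[[x]]$.
\end{assumption}

For $0\leq j\leq r$, let $y_j$ be an equation for the deformation locus of $L^{p^j}$, with $y_0=x$. None of these is divisible by $p$. Set $w_0=x$ and $w_j=y_j/y_{j-1}$, and put $\cO_j=R/(w_j)$ and $\cD_j=\Spec\cO_j$.

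\begin{lemma}\label{lem:branches}
Suppose that $1\leq j\leq r$.
\begin{enumerate}
\item We have $w_j\equiv pu\pmod{y_{j-1}^{p-1}}$ for a unit $u$.
\item $\cO_j$ is a discrete valuation ring, finite and flat over $W$. If $e_j$ is its degree and $e_0=1$, then $R/(w_i,w_j)$ has length $e_i$ for $i<j$. In particular, $y_r$ is square-free.
\item The deformation of $L^{p^j}$ over $\cO_j$ is not a $p$-th power on the geometric generic fiber.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $y=y_{j-1}$. Obstructions are additive in the line bundle, so Remark~\ref{rem:equation} gives $(y_j,y^2)=(py,y^2)$. That is, $(w_j,y)=(p,y)$. Next, modulo $(p,y^p)$, the $p$-th power of a function depends only on its class modulo $y$. Applying this to transition functions shows that $L^{p^j}$ deforms over $R/(p,y^p)$. As $p\nmid y$, we obtain $w_j\in(p,y^{p-1})$, and (1) follows.

Thus $w_j$ has constant term of valuation $1$ and is non-zero modulo $p$. It is therefore a unit times an Eisenstein polynomial. Its image in $\cO_i$ is $pu$ for $i<j$. This proves (2).

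A $p$-th root as in (3) would extend over a finite extension of $\cO_j$. The group $\operatorname{Pic}(X_\F)[p]$ embeds in $H^0(\Omega^1_{X_\F})=0$, so this root would be a deformation of $L^{p^{j-1}}$. But $y\neq0$ in $\cO_j$.
\end{proof}

\subsection{Semiregularity along arcs}

\begin{definition}
Let $M$ be a line bundle on $X_\F$. A map $f:C\to X_\F$ from a prestable curve \textbf{has class} $M$ if $\int_Cf^*\xi=(c_1(M),\xi)$ for all $\xi\in H^2_{\cris}(X_\F/W)$. This condition is open and closed in families.
\end{definition}

\begin{definition}
For a family of maps $f:C\to\cX$ over a base, contraction with $\omega$ and $df\in H^0(f^*\Theta\otimes\omega_C)$ defines the \textbf{cosection}
\[
\sigma:H^1(C,f^*\Theta)\to H^1(C,\omega_C)=\cO .
\]
Here $\omega_C$ is the relative dualizing sheaf. By Serre duality, $\sigma$ and $df$ have the same zero scheme in the base.
\end{definition}

\begin{proposition}\label{prop:semireg}
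Take an arc through the closed point of $\Spec R$, and set $B=V/t^i$ and $B'=V/t^{i'}$, where $i\leq i'\leq2i$. Let $M$ be a line bundle on $\cX_B$, let $f:C\to\cX_B$ be a map whose closed fiber has class $M_\F$, and let $C'$ be a lift of $C$ over $B'$. Then the obstructions to extending $f$ over $C'$ and $M$ over $\cX_{B'}$ satisfy
\[
\sigma(\ob f)=\pm(\ob M,\omega),
\]
with a universal sign.
\end{proposition}
\begin{proof}
Let $W[[\underline z]]$ be a versal deformation ring for $C_\F$. The curve $C'$ and the uniformizer give a surjection $W[[t,\underline z]]\to B'$. Let $D$ be the $p$-complete divided power envelope of $W[[t,\underline z]]\to B$. After a change of the coordinates $\underline z$, it is the envelope of an ideal $(p,t^b,\underline z)$, and so it is a subring of $K[[t,\underline z]]$. The trivial divided powers on $\ker(B'\to B)$ give a map $D\to B'$.

We have two functionals on the free $D$-module $H^2_{\cris}(\cX_B/D)$. The first is $(c_1(M),\,\cdot\,)$. For the second, give $W[[\underline z]]$ the logarithmic structure of the divisor of singular curves, and pull back along $f$ to the logarithmic crystalline cohomology of $C$; see~\cite[\S6]{Kat}. This cohomology is computed by the complex $\cO\to\omega_C$ of the versal curve. In degree $2$, the trace identifies it with $D$, with its trivial connection.

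Both functionals are horizontal. (For the second, logarithmic horizontality suffices, because $D$ is a domain.) They agree at $t=\underline z=0$ by hypothesis. Since $D\subset K[[t,\underline z]]$, they are equal.

Now change base to $B'$, and evaluate on $\omega\in H^2_{\dR}(\cX_{B'})$. The image of the crystalline class $c_1(M)$ in $H^2(\cO)$ is $\pm\ob M$; see~\cite[\S3]{BO}. So the first functional gives $\pm(\ob M,\omega)$. To compute the second, choose local extensions $f_a$ of $f$ over $C'$. Their differences $\xi_{ab}$ form a cocycle representing $\ob f$. Each $f_a^*\omega$ vanishes, since the complex $\cO\to\omega_{C'}$ has no term in degree $2$, and the crystalline homotopy between $f_a^*$ and $f_b^*$ is contraction with $\xi_{ab}$. The pullback of $\omega$ is therefore represented by the cocycle $\pm\omega(\xi_{ab},df)$, whose trace is $\pm\sigma(\ob f)$.
\end{proof}

\begin{corollary}\label{cor:curve_to_bundle}
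If a map of class $M$ deforms over $V/t^i$, then so does $M$.
\end{corollary}
\begin{proof}
Apply the proposition successively to $V/t^{b+1}\to V/t^b$ for $b<i$.
\end{proof}

\subsection{Existence of slices}

The next lemma uses an argument of Deligne~\cite{Del}.

\begin{lemma}\label{lem:slice}
Let $\cX/R$ be as in Assumption~\ref{assump:family}. Let $h$ be a polarization of unit square such that the Kodaira--Spencer map identifies the tangent module of $R/W$ with $h^\perp\subset H^1(\Omega^1)\simeq H^1(\Theta)$. Let $L$ be a line bundle on the fiber over a point $R\to W$, and suppose that the projection of $c_1(L)$ to $h^\perp$ has unit square. Then, for every $r\geq1$, this point is the point $x=0$ of a quotient $R\to W[[x]]$ that satisfies Assumption~\ref{assump:slice}.
\end{lemma}
\begin{proof}
The first-order obstruction of $L_\F$ is non-zero. So we can write $R=W[[x,t_1,\ldots,t_b]]$, where the given point is the origin and $x=0$ is the deformation locus of $L$. It is enough to show that the equation for $L^{p^r}$ is non-zero modulo $p$, since it then stays so after substituting suitable powers of $x$ for the $t_i$.

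Suppose that $L^{p^r}$ deforms over $R/p$. The projection to $h^\perp$ of its crystalline Chern class is a non-zero horizontal element of $H^2_{\dR}(\cX/R)$ on which Frobenius acts by $p$. Divide it by the largest possible power of $p$, and reduce modulo $p$. We obtain a horizontal class $\xi\neq0$ that is killed by Frobenius, and hence lies in $\Fil^1$. By the hypothesis on Kodaira--Spencer, the graded pieces of the connection are injective on $\mathrm{gr}^1$ and $\mathrm{gr}^2$ of $h^\perp$. Therefore $\xi=0$, a contradiction.
\end{proof}

\section{Two-periodic Koszul complexes}\label{sec:koszul}

\subsection{Change of isotropic subbundle}

\begin{definition}
Let $Z$ be a Noetherian scheme, let $E$ be a vector bundle on it, and let $(s,\sigma)$ be a section of $E\oplus E^\vee$. The odd operator $\iota_s+\sigma\wedge$ on $\bigwedge E^\vee$ has square $\sigma(s)$. If $\sigma(s)=0$, then we obtain a $2$-periodic complex, which is locally contractible away from the zero set of $(s,\sigma)$. For a coherent sheaf $\cF$ and a closed set $Z'$ containing this zero set, put
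\[
\chi(s,\sigma;\cF)=\bigl[H^{\mathrm{even}}(\cF\otimes{\textstyle\bigwedge}E^\vee)\bigr]-\bigl[H^{\mathrm{odd}}(\cF\otimes{\textstyle\bigwedge}E^\vee)\bigr]\in G_0(Z').
\]
\end{definition}

\begin{remark}\label{rem:deformation}
This class is additive in $\cF$. By the homotopy invariance of $G_0$, it is constant in any family over $\mathbb{A}^1$ in which $\cF$ is flat and the zero set stays within $Z'\times\mathbb{A}^1$. In particular, suppose that $s$ and $\sigma$ have entries in an ideal $J$ defining $Z'$, and that their linear parts $(s_1,\sigma_1)$ on the normal cone $\Spec\mathrm{gr}_J\cO_Z$ vanish only along the zero section. Deformation to the normal cone then gives $\chi(s,\sigma;\cF)=\chi(s_1,\sigma_1;\mathrm{gr}_J\cF)$.
\end{remark}

\begin{lemma}\label{lem:spinor}
Let $E'\subset E\oplus E^\vee$ be a maximal isotropic subbundle that has an isotropic complement and meets each fiber of $E^\vee$ in even dimension. Suppose that $(s,\sigma)$ is a section $s'$ of $E'$. Then $\chi(s,\sigma;\cF)$ is the class of the Koszul complex of $s'$ on $\cF$, tensored with a line bundle.
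\end{lemma}
\begin{proof}
View $\bigwedge E^\vee$ as the spinor module for the Clifford algebra of $E\oplus E^\vee$. The annihilator of $E'$ in it is a line bundle $\lambda$, whose parity is that of $\dim(E'\cap E^\vee)$. An isotropic complement gives an isomorphism $\lambda\otimes\bigwedge E'^\vee\simeq\bigwedge E^\vee$, under which $E'$ acts by contraction.
\end{proof}

\subsection{Hochster's invariant}

We use the notation of Lemma~\ref{lem:branches}, with $S=\Spec W[[x]]$. For a scheme or stack $Y$ of finite type over $S$, let $\spe_j:A_*(Y)\to A_{*-1}(Y_\F)$ be restriction to the generic point of $\cD_j$ followed by specialization~\cite[\S20.3]{Ful}. Set
\[
\theta=\sum_{j<r}e_j(\spe_j-\spe_r).
\]
This commutes with proper pushforward and flat pullback. It is a version of the invariant of~\cite{Hoc}.

\begin{lemma}\label{lem:hochster}
Let $Z$ be an equidimensional quasi-projective $S$-scheme on which $w_r$ is a non-zero-divisor. Let $(s,\sigma)$ be a section of $E\oplus E^\vee$ with $\sigma(s)=y_r$, and let $Y$ be the zero scheme of $s$. Then the cohomology defining $\chi(s,\sigma;\cO_Z/w_r)$ is supported on $Y_\F$, and its class there has leading term $\theta(e(E,s))$, where $e(E,s)\in A_*(Y)$ is the localized Euler class.
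\end{lemma}
\begin{proof}
Write $w=w_r$ and $y=y_{r-1}$. Let $P$ be the $\Z/2$-graded sheaf $\cO\oplus\cO$, with the operator that is $w$ from the odd part to the even part and $-y$ in the other direction. Then $P\otimes\bigwedge E^\vee$ is a $2$-periodic complex, quasi-isomorphic to $\bigwedge E^\vee/w$. Filter it by the canonical truncations of the Koszul complex $(\bigwedge E^\vee,\iota_s)$. Up to acyclic subcomplexes, the graded pieces are $P\otimes H_i$, where the $H_i$ are the Koszul homology sheaves. These are killed by $wy$. So our class is $\sum(-1)^i\vartheta(H_i)$, where
\[
\vartheta(H)=[H[y]/wH]-[H[w]/yH]\in G_0(Y_\F),
\]
and $H[y]$ and $H[w]$ denote kernels.

The function $\vartheta$ is additive, so it suffices to evaluate it on $H=\cO_{Y_1}$ for an integral subscheme $Y_1\subset Y$. If $Y_1$ lies over the closed point, then $\vartheta(H)=0$. If it dominates $\cD_j$ with $j<r$, then $\vartheta(H)=[H/w]$, and $w$ has valuation $e_j$ in $\cO_j$. If it dominates $\cD_r$, then $\vartheta(H)=-[H/y]$, and $y$ has valuation $\sum_{j<r}e_j$ in $\cO_r$. Thus $\vartheta$ lowers the filtration by one step, and induces $\theta$ on leading terms.
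\end{proof}

\section{Inseparable stable maps}\label{sec:maps}

Assumptions~\ref{assump:family} and~\ref{assump:slice} are in force throughout this section.

\subsection{Virtual classes and Frobenius}

\subsubsection{}\label{subsubsec:virtual}
The stack of stable maps of given degree to $\cX/S$ is proper over $S$. It has finite stabilizers, which may be non-reduced, and a projective coarse space~\cite{AO}. Let $\cM_i$ be the union of the connected components whose closed fibers parameterize maps of class $L^{p^i}$. By the comparison between crystalline and de Rham cohomology~\cite{BO}, its points in characteristic $0$ are the maps whose homology class is $(c_1(L^{p^i}),\,\cdot\,)$. By Corollary~\ref{cor:curve_to_bundle}, it is supported over $\cD_0\cup\cdots\cup\cD_i$.

The map $\cM_i\to\fM_S$ is representable and has the usual perfect obstruction theory, dual to $R\Gamma(C,f^*\Theta)$; see~\cite{BF}. We obtain a class $[\cM_i]^{\vir}$ in the Chow group~\cite{EG} of the quotient stack $\cM_i$, and we set
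\[
c_{i,j}=\spe_j[\cM_i]^{\vir}.
\]
Since $y_i$ has a simple zero along $\cD_j$, the family $\cX$ is transverse to the Hodge locus of the curve class at the generic point of $\cD_j$. In characteristic $0$, the virtual class of such a transverse family is the reduced class of its fiber~\cite{MP,KT,Ob1}. So $c_{i,j}$ is the class described in the introduction.

\begin{construction}
For a prestable curve $C$ over a base of characteristic $p$, let $F:C\to C^{(p)}$ be the relative Frobenius. The assignment $C\mapsto C^{(p)}$ is a flat morphism $\Fr:\fM\to\fM$. Over $\cO_r/p$, set
\[
\cM'=\cM_{r-1,\cO_r/p}\times_{\fM,\Fr}\fM .
\]
Its points are pairs $(C,f':C^{(p)}\to\cX)$. Define $\iota:\cM'\to\cM_r$ by $f=f'\circ F$.

The Cartier sequence
\begin{equation}\label{eqn:cartier}
0\to\cO_{C^{(p)}}\to F_*\cO_C\xrightarrow{\ d\ }F_*\omega_C\xrightarrow{\ \mathrm{tr}\ }\omega_{C^{(p)}}\to0
\end{equation}
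is exact over any base. At a node with branch coordinates $z_1,z_2$, this follows from $d(z_a^i)=iz_a^i\,d\log z_a$. Therefore, $\iota$ identifies $\cM'$ with the zero scheme of $df$, or equivalently of $\sigma$, in $\cM_{r,\cO_r/p}$.
\end{construction}

\begin{remark}\label{rem:integrals}
The slicing argument of~\cite{KV} needs only a quotient stack with finite stabilizers and projective coarse space. It gives a finite flat cover of $\cM_i$ by a projective $S$-scheme. We integrate $\ell$-adic classes over cycles by pulling back to such a cover and dividing by its degree. This is independent of the cover and commutes with specialization.

The morphism $\Fr$ has degree $p^{\dim\fM}$, as one sees by comparing it with the Frobenius of a smooth chart. It is compatible with the evaluation maps, and $\Fr^*\alpha=p^{\deg\alpha}\alpha$ because $\alpha$ is the class of a cycle defined over $\F_p$. Hence, for $c\in A_*(\cM_{r-1,\F})$,
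\begin{equation}\label{eqn:degree}
\int_{\iota_*\Fr^*c}\alpha\cdot\mathrm{ev}^*\gamma=p^{3g-3+n-\deg\alpha}\int_c\alpha\cdot\mathrm{ev}^*\gamma .
\end{equation}
\end{remark}

\subsection{A chart}

\begin{construction}\label{const:chart}
Let $h$ be a polarization of $\cX$. A high power of $\omega_C^{\log}\otimes f^*h^3$ defines a quasi-projective map from $\cM_r$ to the stack of prestable curves equipped with a very ample line bundle of fixed degree and with vanishing $H^1$. This last stack is smooth over $\fM_S$, and is the quotient of a quasi-projective scheme by a linearized action of a general linear group. Let $U$ be a quasi-projective approximation to it, in the sense of~\cite{EG}. By Jouanolou's device, we may replace $U$ by an affine scheme, and find an affine space bundle $Y$ over the pullback of $\cM_r$ to $U$ whose total space is affine. The map $Y\to\cM_r$ is smooth. For a good enough approximation, it induces an isomorphism on the Chow groups of the closed fibers in the degree of $c_{r,j}$. So it suffices to prove Theorem~\ref{thm:cycles} on $Y_\F$.

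Embed $Y$ in $A=U\times\mathbb{A}^b$, with ideal $I$, so that it is nowhere dense in the fibers over $S$. As $Y$ is affine, its obstruction theory over $\fM_S$ is represented by a map of complexes
\[
[E^\vee\to\Omega_{A/\fM_S}|_Y]\to[I/I^2\to\Omega_{A/\fM_S}|_Y].
\]
After replacing $A$ by an affine \'etale neighborhood of $Y$, we can extend $E$ to $A$, and lift $E^\vee\to I/I^2$ to a section $s$ of $E$ with zero scheme $Y$. Then $e(E,s)$ is the pullback of $[\cM_r]^{\vir}$. Over $Y$, the bundle $E$ surjects onto $H^1(C,f^*\Theta)$, so $\sigma$ gives a section of $E^\vee|_Y$. Lift it to a section $\tilde\sigma$ over $A$.
\end{construction}

\begin{lemma}\label{lem:relation}
After multiplying $\omega$ by a unit of $R$, the function $\tilde\sigma(s)-y_r$ lies in the integral closure of $I^2$ in a neighborhood of $Y_\F$.
\end{lemma}
\begin{proof}
Take an arc in $A$ centered on $Y_\F$, and let $i\leq v(I)$ be a positive integer. We obtain a stable map $f$ over $V/t^i$, and a lift of its source over $V/t^{2i}$. The obstruction to extending $f$ is the image of $s$, so $\sigma(\ob f)=\tilde\sigma(s)$ modulo $t^{2i}$. By Corollary~\ref{cor:curve_to_bundle}, $v(y_r)\geq i$. By Remark~\ref{rem:equation}, we then have $(\ob L^{p^r},\omega)=uy_r$ modulo $t^{2i}$, for a unit $u\in R$ that is independent of the arc. Rescale $\omega$ by $\pm u^{-1}$ and apply Proposition~\ref{prop:semireg}.
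\end{proof}

\subsection{The normal cone of the inseparable locus}

Let $A_r=A\times_S\cD_r$, and let $Y'\subset A_r$ be the pre-image of $\cM'$ in $Y$. Its ideal is $I'=(s,\tilde\sigma,p)$, and $Y'_{\red}$ is affine over $\F$. Let $\mathsf{N}$ be the restriction to $Y'_{\red}$ of the normal sheaf $\Spec\operatorname{Sym}\bigl(I'/(I'^2,p)\bigr)$ of $Y'$ in $A_r/p$. The sections $s$ and $\tilde\sigma$ induce linear maps
\[
s_1:\mathsf{N}\to E,\qquad\sigma_1:\mathsf{N}\to E^\vee .
\]

\begin{construction}\label{const:Eprime}
Let $\cB=F_*\cO_C/\cO_{C^{(p)}}$ be the sheaf of locally exact differentials, studied for smooth curves by Raynaud~\cite{Ray}. It is flat over the base. On $Y'_{\red}$, we have an exact triangle of perfect complexes $\mathbb{T}'\to\mathbb{T}\to\mathbb{B}$, where
\[
\mathbb{T}'=R\Gamma(C^{(p)},f'^*\Theta),\qquad\mathbb{T}=R\Gamma(C,f^*\Theta),\qquad\mathbb{B}=R\Gamma(C^{(p)},f'^*\Theta\otimes\cB).
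\]
The vector bundle stacks $h^1/h^0(\mathbb{T}')$ and $h^1/h^0(\mathbb{T})$ parameterize torsors under $f'^*\Theta$ and $f^*\Theta$. Our chart provides a smooth surjection $E\to h^1/h^0(\mathbb{T})$. Set
\[
E'=h^1/h^0(\mathbb{T}')\times_{h^1/h^0(\mathbb{T})}E,
\]
with projection $\partial:E'\to E$. As $H^0(\mathbb{T}')\to H^0(\mathbb{T})$ is injective at every point, $E'$ is a vector bundle, and $\mathbb{B}\simeq[E'\xrightarrow{\partial}E]$.

A point of $\mathsf{N}$ gives a square-zero extension in characteristic $p$, with a map to $A_r$. The torsor of local extensions of $f'$ over it induces the torsor of local extensions of $f$, and the latter is the image of $s_1$. This defines a linear map $s':\mathsf{N}\to E'$ with $\partial s'=s_1$.
\end{construction}

\begin{lemma}\label{lem:isotropic}
There is a map $\psi:E'\to E^\vee$ with the following properties.
\begin{enumerate}
\item $(\partial,\psi)$ embeds $E'$ in $E\oplus E^\vee$ as a maximal isotropic subbundle, which meets each fiber of $E^\vee$ in even dimension.
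\item $s'$ is a closed immersion, and $\sigma_1=\psi s'$ at every closed point of $\mathsf{N}$ where $s_1$ vanishes.
\end{enumerate}
\end{lemma}
\begin{proof}
The pairing $(u_1,u_2)\mapsto\mathrm{tr}(u_1\,du_2)$ on $\cB$ is alternating. By~\eqref{eqn:cartier} and duality for $F$, it identifies $\cB$ with $R\mathcal{H}om(\cB,\omega_{C^{(p)}})$. Tensoring with $\omega$ gives a perfect \emph{symmetric} pairing on $f'^*\Theta\otimes\cB$, and hence a perfect symmetric pairing $\mathbb{B}\otimes\mathbb{B}\to\cO[-1]$. Since the base is affine and $2$ is invertible, we can represent it by a symmetric map of complexes. This amounts to a map $\psi:E'\to E^\vee$ with $\langle\psi\xi,\partial\xi\rangle=0$ for all $\xi$. At each point, $\psi$ restricts on $\ker\partial=H^0(\mathbb{B})$ to the duality isomorphism onto $H^1(\mathbb{B})^\vee\subset E^\vee$. So $E'$ and $E$ have the same rank, $(\partial,\psi)$ is a maximal isotropic embedding, and $E'\cap E^\vee=H^0(\mathbb{B})$.

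The same construction shows, as in~\cite{Mum}, that the parity of $h^0(\mathcal{V}\otimes\cB)$ is locally constant in any family of prestable curves with a symplectic bundle $\mathcal{V}$. Such pairs are unobstructed, so we can deform to a smooth curve. The stack of symplectic bundles on a smooth curve is connected, so we can then take $\mathcal{V}$ to be trivial. Its rank is even, and (1) follows.

A closed point of $\mathsf{N}$ with $s_1=0$ gives a small extension over which $f$ extends to a stable map $\tilde f$. If the $\tilde f'_a$ are local extensions of $f'$, then the differences $\tilde f-\tilde f'_a\circ F$ glue to a section $\nu$ of $f'^*\Theta\otimes\cB$. Up to a universal sign, $\nu\in H^0(\mathbb{B})$ is the value of $s'$. If it vanishes, then $\tilde f$ factors through $F$, and our point of $\mathsf{N}$ is zero. Thus the linear map $s'$ is injective on fibers, and so is a closed immersion. Finally, $d\tilde f=d\nu$, so $\sigma_1$ is the functional $\xi\mapsto\mathrm{tr}\,\omega(\xi,d\nu)$. This is $\psi s'$, after replacing $\psi$ by $-\psi$ if necessary.
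\end{proof}

\begin{lemma}\label{lem:cone}
Let $\mathsf{C}$ be the normal cone of $Y'$ in $A_r$. Then $\mathsf{C}_{\red}\subset\mathsf{N}$, and $0^!_{E'}s'_*[\mathsf{C}]$ is the pullback to $Y'_{\red}$ of $\sum_{j<r}e_j\Fr^*c_{r-1,j}$.
\end{lemma}
\begin{proof}
Take an arc over $\cO_r$, and suppose that a map of class $L^{p^{r-1}}$ deforms over $V/t^i$. Corollary~\ref{cor:curve_to_bundle} gives $v(y_{r-1})\geq i$. Since $w_r=0$ in $V$, Lemma~\ref{lem:branches}(1) now gives
\begin{equation}\label{eqn:p_small}
v(p)\geq(p-1)i\geq2i .
\end{equation}
So $p$ is in the integral closure of $I'^2$, and its class in $I'/I'^2$ is nilpotent on $\mathsf{C}$. This proves the first assertion.

Let $\cM''=\cM_{r-1}\times_S\cD_r$, which is a nilpotent thickening of $\cM_{r-1,\F}$. Its virtual class is the intersection of $[\cM_{r-1}]^{\vir}$ with the principal divisor $\cD_r$. Cycles lying over the closed point contribute nothing to this intersection, which is therefore $\sum_{j<r}e_jc_{r-1,j}$. So it is enough to show that the cycle $s'_*[\mathsf{C}]$ is the flat pullback to $E'$ of the cycle of the intrinsic normal cone of $\cM''$ over $\fM_{\cO_r}$.

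This can be checked locally in the smooth topology, and after $p$-adic completion. We may thus replace $\fM$ by a smooth chart $U$ on which $\Fr$ lifts to a flat map $U\to\fM$, and $A$ by its base change over $U$. Then $Y'$ is smooth over the reduction modulo $p$ of the pullback $\cM''_U$ of $\cM''$ along this lift. Locally, lift $Y'$ to a scheme $Y''$ smooth over $\cM''_U$, and extend its embedding in $A_r$ to $Y''$. The ideal $I''$ of $Y''$ satisfies $I'=I''+(p)$, and its normal cone is the flat pullback of the intrinsic normal cone of $\cM''$. By~\eqref{eqn:p_small}, applied to $Y''$, the ideals $I'$ and $I''$ have the same integral closure, and hence the same normalized blow-up. The natural finite map from $\mathsf{C}$ to the normal cone of $Y''$ therefore carries one fundamental cycle to the other. It is compatible with the maps to $E'$, since both are defined by the torsor of local extensions of $f'$.
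\end{proof}

\subsection{The cycle identity}

\begin{proof}[Proof of Theorem~\ref{thm:cycles}]
Shrink $A$ to the neighborhood of $Y_\F$ from Lemma~\ref{lem:relation}; this does not affect specialization. Let $\widetilde A\to A$ be the normalized blow-up of $I$, with exceptional divisor $D$. On $\widetilde A$, the section $s$ spans a line subbundle $\cO(D)\subset E$, and $\tilde\sigma(s)-y_r$ is a section of $\cO(-2D)$. Let $Z\to\widetilde A$ be the affine space bundle of retractions $\rho:E\to\cO(D)$, and on $Z$ set
\[
\sigma'=\tilde\sigma-\frac{\tilde\sigma(s)-y_r}{\rho(s)}\,\rho .
\]
Then $\sigma'(s)=y_r$, and $\sigma'\equiv\tilde\sigma$ modulo $I\cO_Z$. Put $Z_r=Z\times_S\cD_r$, and let $Z'\subset Z_r$ be the pre-image of $Y'$. Since $df\neq0$ in characteristic $0$, the zero set of $(s,\sigma')$ on $Z_r$ is $Z'$. We will compute the leading term of
\[
\chi=\chi(s,\sigma';\cO_{Z_r})
\]
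in two ways, in the Chow group of the pre-image of $Y_\F$.

First, by Lemma~\ref{lem:hochster}, it is $\theta(e(E,s)\cap[Z])$.

Next, let $\mathsf{C}_Z$ be the normal cone of $Z'$ in $Z_r$. By Lemma~\ref{lem:cone}, its reduced scheme lies in the pullback of $\mathsf{N}$. Let $\sigma'_1$ be the linear part of $\sigma'$. It differs from $\sigma_1$ by a linear function of $s_1$. On $\mathsf{C}_{Z,\red}\times\mathbb{A}^1$, consider the section
\[
\tau_u=\bigl(s_1,\ (1-u)\sigma'_1+u\,\psi s'\bigr)
\]
of $E\oplus E^\vee$. It is isotropic, since $\sigma'_1(s_1)=0$ and $\langle\psi s',\partial s'\rangle=0$. Where $s_1$ vanishes, it equals $(\partial,\psi)s'$ by Lemma~\ref{lem:isotropic}(2). So it vanishes only along the zero section. By Remark~\ref{rem:deformation} and d\'evissage to $\mathsf{C}_{Z,\red}$, we obtain
\[
\chi=\chi(\tau_0;\cO_{\mathsf{C}_Z})=\chi(\tau_1;\cO_{\mathsf{C}_Z}).
\]
Now $\tau_1$ is the section $s'$ of the subbundle $E'$, which has an isotropic complement because $Y'_{\red}$ is affine. By Lemmas~\ref{lem:isotropic}(1) and~\ref{lem:spinor}, the leading term of $\chi$ is $0^!_{E'}s'_*[\mathsf{C}_Z]$.

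The two leading terms have the same dimension, since $E$ and $E'$ have the same rank. So they are equal. Both are pulled back from $\widetilde A$, and pullback along an affine space bundle is injective on Chow groups. We can therefore descend the equality to $\widetilde A$ and push it forward to $A$, obtaining
\[
\theta(e(E,s))=0^!_{E'}s'_*[\mathsf{C}]\in A_*(Y_\F).
\]
The left side is the pullback of $\sum_{j<r}e_j(c_{r,j}-c_{r,r})$, and Lemma~\ref{lem:cone} identifies the right side.
\end{proof}

\section{Orbits in quadratic lattices}\label{sec:lattices}

Let $\Lambda$ be the dual of an integral lattice $\Lambda^\vee$ of signature $(3,b-3)$, where $b\geq5$, and let $\delta=[\Lambda:\Lambda^\vee]$. Write $q(\beta)=q(\beta,\beta)$ for its form, and set $G=\Spin(\Lambda_\Q)$. Fix an arithmetic subgroup $\Gamma\subset G(\Q)$ preserving $\Lambda$.

\subsection{Primitive vectors}

\begin{remark}\label{rem:groups}
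The group $G$ is isotropic over $\Q$ and has real rank at least $2$, so $\Gamma$ is a congruence subgroup; see~\cite{Rag,PR}. The stabilizer $G_\beta$ of a non-zero vector is a spin group of indefinite signature and of rank at least $3$ as a quadratic space, extended by a vector group when $q(\beta)=0$. In every case, $G_\beta$ satisfies strong approximation, and $\Gamma\cap G_\beta$ is Zariski dense in it. The group $G(\R)$ acts transitively on the non-zero real vectors of a given square, since these form a connected manifold.
\end{remark}

\begin{lemma}\label{lem:orbits}
There is a multiple $N_0$ of $2\delta$ such that any two primitive vectors of $\Lambda$ that have the same square and are congruent modulo $N_0$ are conjugate under $\Gamma$.
\end{lemma}
\begin{proof}
Choose a compact open subgroup $\prod K_\ell$ whose rational points lie in $\Gamma$. For almost all $\ell$, the lattice $\Lambda_{\Z_\ell}$ is self-dual and $K_\ell=\Spin(\Lambda_{\Z_\ell})$. This group is transitive on the primitive vectors of each square, by Witt's and Lang's theorems; compare~\cite[\S4.1]{Mad}. At each of the remaining primes, the orbit maps are submersions onto the level sets of $q$, and the set of primitive vectors is compact. So two primitive vectors of the same square that are congruent modulo a fixed power of $\ell$ are conjugate under $K_\ell$. This determines $N_0$.

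Our two vectors are now conjugate at every place. They are conjugate under $G(\Q)$ by the Hasse principle for $G_\beta$, and then under $\Gamma$ by strong approximation.
\end{proof}

\begin{lemma}\label{lem:planes}
There are finitely many planes $\Pi\subset\Lambda_\Q$ of signature $(1,1)$ such that every primitive vector of $\Lambda$ is conjugate under $\Gamma$ to a vector in one of them.
\end{lemma}
\begin{proof}
Set $\Z_{N_0}=\prod_{\ell\mid N_0}\Z_\ell$. By compactness, it is enough to treat the vectors lying in a small neighborhood $\Omega=\xi+N_0^i(\Lambda\otimes\Z_{N_0})$ of a given primitive $\xi\in\Lambda\otimes\Z_{N_0}$. Choose a primitive isotropic $\lambda\in\Lambda^\vee$ such that $q(\xi,\lambda)$ is non-zero in each $\Z_\ell$. Take $i\geq1$ so large that, on $\Omega$, the function $q(\,\cdot\,,\lambda)$ generates a fixed ideal $\mathfrak{a}\subset\Z_{N_0}$, and $q$ is constant modulo $2N_0\mathfrak{a}$.

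Choose $\eta\in\Lambda\cap\Omega$, set $c=q(\eta,\lambda)\neq0$, and let $c'$ be the prime-to-$N_0$ part of $c$. At the primes dividing $c'$, the lattice $\lambda^\perp/\lambda$ is self-dual of rank at least $3$, and so it primitively represents every value. Adding elements of $N_0^i(\Lambda\cap\lambda^\perp)$ to $\eta$, we obtain for each $u\in\Z/c'$ a vector $\eta_u\in\Lambda\cap\Omega$ with
\[
q(\eta_u,\lambda)=c,\qquad q(\eta_u)\equiv u\pmod{c'},
\]
which is not a multiple of $\lambda$ modulo any prime dividing $c'$.

Now let $\beta\in\Lambda\cap\Omega$ be primitive, and take $u\equiv q(\beta)$. Then $j=(q(\beta)-q(\eta_u))/2N_0c$ is an integer. The vector $\eta_u+N_0j\lambda$ is primitive, has square $q(\beta)$, and is congruent to $\beta$ modulo $N_0$. By Lemma~\ref{lem:orbits}, the planes $\Q\eta_u+\Q\lambda$ have the required property.
\end{proof}

\section{The multiple cover formula}\label{sec:formula}

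We return to a complex hyperk\"ahler manifold $X$ with $b_2\geq5$. Fix $\alpha$, and set $\varepsilon=3g-3+n-\deg\alpha$.

\subsection{Deformation invariance and monodromy}\label{subsec:monodromy}

\subsubsection{}
Let $\mathcal{T}$ be the connected component of the Teichm\"uller space that contains $X$. The cohomology of each of its members is identified with $H=H^*(X,\Q)$. We use two standard facts.
\begin{enumerate}
\item For $0\neq\beta\in\Lambda$, the functional $I_\beta=\langle\alpha;\,\cdot\,\rangle_\beta$ on $H^{\otimes n}$ is the same for all projective members of $\mathcal{T}$ on which $\beta$ is a Hodge class of positive degree for some polarization. Indeed, reduced invariants are those of the twistor family, and so are unchanged by K\"ahler deformations that keep $\beta$ of Hodge type~\cite{BL,MP,Ob1}. The pairs consisting of a member of $\mathcal{T}$ on which $\beta$ is Hodge and a K\"ahler class positive on $\beta$ form a connected space, by the description of the hyperk\"ahler metrics in~\cite{AV1}.
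\item The group $G$ acts on $H$ by ring automorphisms~\cite{LL}. Some arithmetic subgroup $\Gamma\subset G(\Q)$ maps onto a subgroup of finite index in the monodromy group of $\mathcal{T}$ acting on $H$; see~\cite[Theorem 3.5]{Ver} and~\cite{Sol}.
\end{enumerate}
We apply Section~\ref{sec:lattices} to this $\Gamma$.

\begin{definition}
By Remark~\ref{rem:groups}, $I_\beta$ is fixed by $G_\beta$. So there is a unique $G$-equivariant morphism
\[
J_\beta:\{\xi\neq0:\ q(\xi)=q(\beta)\}\to(H^{\otimes n})^\vee
\]
of varieties over $\Q$ with $J_\beta(\beta)=I_\beta$. If $\varphi\xi=\beta$ for a point $\varphi$ of $G$ over any field, then $J_\beta(\xi)=I_\beta\circ\varphi$. The morphism $J_\beta$ depends only on the $\Gamma$-orbit of $\beta$.
\end{definition}

\subsection{The choice of $N$}

\begin{construction}\label{const:N}
For each plane $\Pi$ from Lemma~\ref{lem:planes}, there is a member of $\mathcal{T}$ with rational N\'eron--Severi group $\Pi$, and it is projective~\cite{Huy}. Choose three pairwise independent ample classes on it. The conjugate complex structure is also in $\mathcal{T}$, and is polarized by their negatives. This gives a finite list of triples $(X,h,\Pi)$. After a small deformation preserving $\Pi$, each $X$ is the fiber over an algebraic point of a polarized family defined over a number field, with smooth base, whose Kodaira--Spencer map is an isomorphism onto $h^\perp$.

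There is a rational polynomial $\kappa$ in the Chern classes with $\int\kappa\xi\eta=q(\xi,\eta)/\delta$. For instance, one can take a multiple of a component of $\sqrt{\mathrm{td}}$; see~\cite{NW}. Spread out the finitely many families, together with the line bundles in each $\Pi$. Let $N$ be a multiple of $N_0$ such that, for every prime $p\nmid N$:
\begin{itemize}
\item $p$ is unramified in the fields of definition, and the completion of each family at the reduction of $X$ satisfies Assumption~\ref{assump:family} and the hypotheses on $h$ in Lemma~\ref{lem:slice};
\item each lattice $\Pi\cap\Lambda$ is self-dual at $p$, and its three chosen classes are pairwise independent modulo $p$.
\end{itemize}
\end{construction}

For $\beta$ primitive and $k$ prime to $N$, write $\beta^{(k)}$ for any primitive class of square $k^2q(\beta)$ that is congruent to $k\beta$ modulo $N$. By Lemma~\ref{lem:orbits}, it is unique up to $\Gamma$. Note that $(\beta^{(k)})^{(k')}$ is a choice of $\beta^{(kk')}$.

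\subsection{Induction on the divisibility}

\begin{proposition}\label{prop:recursion}
Let $\beta$ be primitive, let $a,r\geq1$, and let $p\nmid aN$ be a prime. Then $\beta^{(p^r)}$ exists, and
\begin{equation}\label{eqn:recursion}
J_{ap^r\beta}(p\xi)=J_{a\beta^{(p^r)}}(p\xi)+p^\varepsilon J_{ap^{r-1}\beta}(\xi)
\end{equation}
for all non-zero $\xi$ with $q(\xi)=q(ap^{r-1}\beta)$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:planes}, we can assume that $\beta$ lies in one of the planes $\Pi$. Of the three classes chosen in $\Pi$, at most one is orthogonal to $\beta$, and at most one is proportional to $\beta$ modulo $p$. So our list contains a triple $(X,h,\Pi)$ such that $q(h,\beta)>0$ and such that $h$ and $\beta$ span $\Pi\cap\Lambda$ at $p$. Let $L$ be the line bundle on $X$ with $c_1(L)=\delta a\beta$. A curve of class $L$ then has homology class $a\beta$, and the projection of $c_1(L)$ to $h^\perp$ has unit square.

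Let $\cX/R$ be the completed family from Construction~\ref{const:N}, and fix an isomorphism $\overline K\simeq\C$ that identifies the geometric fiber over its given $W$-point with $X$. Lemma~\ref{lem:slice} provides a slice to which Theorem~\ref{thm:cycles} applies. Let $X_j$ be the complex variety lying over a geometric generic point of $\cD_j$, so that $X_0=X$.

Specialization to $X_\F$ identifies the prime-to-$p$ \'etale cohomology of $X_j$ with that of $X$. Since $\Spec(R\otimes_W\overline K)$ is connected, this identification is transport along an \'etale path in the base of our complex family. It therefore differs from a topological parallel transport by an element of the closure of the monodromy group. Let $\Gamma(N)\subset\Gamma$ be the kernel of the action on $\Lambda/N$. Its image has finite index in the monodromy group, so we can view $X_j$ as a member of $\mathcal{T}$ in such a way that the identification is given by an element $u_j$ of the closure of $\Gamma(N)$.

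The deformation of $L^{p^j}$ to $X_j$ has Chern class $\delta a\beta_j$, where $\beta_j=u_j(p^j\beta)$. This class $\beta_j$ is integral. It is primitive away from $p$, and it is primitive at $p$ by Lemma~\ref{lem:branches}(3). It has square $p^{2j}q(\beta)$ and is congruent to $p^j\beta$ modulo $N$. Thus $\beta_j$ is a choice of $\beta^{(p^j)}$, and it has positive degree on $h$.

By \S\ref{subsubsec:virtual}, for $\ell\neq p$, $j\leq i\leq r$ and $\gamma\in H^{\otimes n}\otimes\Q_\ell$, we now have
\[
\int_{c_{i,j}}\alpha\cdot\mathrm{ev}^*\gamma=I_{ap^{i-j}\beta_j}(u_j\gamma)=J_{ap^{i-j}\beta_j}(ap^i\beta)(\gamma).
\]
Set $\xi=ap^{r-1}\beta$. Theorem~\ref{thm:cycles} and~\eqref{eqn:degree} give
\[
\sum_{j=0}^{r-1}e_j\Bigl(J_{ap^{r-j}\beta_j}(p\xi)-J_{a\beta_r}(p\xi)-p^\varepsilon J_{ap^{r-j-1}\beta_j}(\xi)\Bigr)=0 .
\]
For $j\geq1$, the vanishing of the $j$-th summand is~\eqref{eqn:recursion} for the pair $(\beta_j,r-j)$, which holds by induction on $r$. So the summand with $j=0$ also vanishes. This is~\eqref{eqn:recursion} at one point $\xi$, and equivariance gives it at all points.
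\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The classes $\beta^{(k)}$ exist by repeated use of Proposition~\ref{prop:recursion}, and the elements $\varphi_k$ exist by Remark~\ref{rem:groups}. We have to show that
\[
J_{am\beta}(m\xi)=\sum_{k\mid m}(m/k)^\varepsilon J_{a\beta^{(k)}}(k\xi)
\]
for $\xi=a\beta$, or equivalently for every non-zero $\xi$ of that square. When $m=p^r$, this follows by iterating~\eqref{eqn:recursion}. In general, write $m=p^rm'$ with $p\nmid m'$. Apply the prime power case with $am'$ in place of $a$, and then apply the formula for $m'$, known by induction, to each of the classes $\beta^{(p^j)}$.
\end{proof}

\begin{corollary}\label{cor:negative}
After enlarging $N$, we have
\[
\langle\alpha;\gamma\rangle_{m\beta}=m^{3g-3+n-\deg\alpha}\langle\alpha;\gamma\rangle_\beta
\]
for every $\beta\in\Lambda$ with $q(\beta)<0$ and every $m\geq1$ prime to $N$.
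\end{corollary}
\begin{proof}
By~\cite{AV2}, the primitive classes that define walls of K\"ahler cones in $\mathcal{T}$ have square at least $-C$, for a constant $C$. Suppose that $\beta'$ is primitive with $q(\beta')<-C$. On a very general deformation keeping $\beta'$ of Hodge type, the K\"ahler cone is then the whole positive cone, which meets $\beta'^\perp$. There are thus no curves in any multiple of $\beta'$, and all the invariants of these multiples vanish.

Enlarge $N$ so that it is divisible by every prime $p$ with $p^2\leq\delta C$. For a primitive class of negative square, all the terms with $k>1$ in Theorem~\ref{thm:main} now vanish. Applying this to both $\beta$ and $m\beta$, with $a$ the part of the divisibility that is supported at $N$, gives the corollary.
\end{proof}

\begin{thebibliography}{KMPS}
\bibitem[AO]{AO} D. Abramovich and F. Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. 276 (2001).
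\bibitem[AV1]{AV1} E. Amerik and M. Verbitsky, \emph{Teichm\"uller space for hyperk\"ahler and symplectic structures}, J. Geom. Phys. 97 (2015).
\bibitem[AV2]{AV2} E. Amerik and M. Verbitsky, \emph{Collections of parabolic orbits in homogeneous spaces, homogeneous dynamics and hyperk\"ahler geometry}, Int. Math. Res. Not. (2020).
\bibitem[BB]{BB} Y. Bae and T.-H. Buelles, \emph{Curves on K3 surfaces in divisibility 2}, Forum Math. Sigma 9 (2021).
\bibitem[BF]{BF} K. Behrend and B. Fantechi, \emph{The intrinsic normal cone}, Invent. Math. 128 (1997).
\bibitem[BO]{BO} P. Berthelot and A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I}, Invent. Math. 72 (1983).
\bibitem[BL]{BL} J. Bryan and N. C. Leung, \emph{The enumerative geometry of K3 surfaces and modular forms}, J. Amer. Math. Soc. 13 (2000).
\bibitem[CL]{CL} H.-L. Chang and J. Li, \emph{Gromov--Witten invariants of stable maps with fields}, Int. Math. Res. Not. (2012).
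\bibitem[Del]{Del} P. Deligne, \emph{Rel\`evement des surfaces K3 en caract\'eristique nulle}, Lecture Notes in Math. 868 (1981).
\bibitem[EG]{EG} D. Edidin and W. Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).
\bibitem[Ful]{Ful} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.
\bibitem[Hoc]{Hoc} M. Hochster, \emph{The dimension of an intersection in an ambient hypersurface}, Lecture Notes in Math. 862 (1981).
\bibitem[Huy]{Huy} D. Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999); erratum, 152 (2003).
\bibitem[Kat]{Kat} K. Kato, \emph{Logarithmic structures of Fontaine--Illusie}, in Algebraic analysis, geometry, and number theory, Johns Hopkins, 1989.
\bibitem[KL]{KL} Y.-H. Kiem and J. Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).
\bibitem[KMPS]{KMPS} A. Klemm, D. Maulik, R. Pandharipande and E. Scheidegger, \emph{Noether--Lefschetz theory and the Yau--Zaslow conjecture}, J. Amer. Math. Soc. 23 (2010).
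\bibitem[KSV]{KSV} M. Kontsevich, A. Schwarz and V. Vologodsky, \emph{Integrality of instanton numbers and $p$-adic B-model}, Phys. Lett. B 637 (2006).
\bibitem[KT]{KT} M. Kool and R. Thomas, \emph{Reduced classes and curve counting on surfaces I: theory}, Algebr. Geom. 1 (2014).
\bibitem[KV]{KV} A. Kresch and A. Vistoli, \emph{On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004).
\bibitem[LL]{LL} E. Looijenga and V. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997).
\bibitem[Mad]{Mad} K. Madapusi, \emph{Connected components of special cycles on Shimura varieties}, preprint, 2025.
\bibitem[MP]{MP} D. Maulik and R. Pandharipande, \emph{Gromov--Witten theory and Noether--Lefschetz theory}, Clay Math. Proc. 18 (2013).
\bibitem[Mum]{Mum} D. Mumford, \emph{Theta characteristics of an algebraic curve}, Ann. Sci. \'Ecole Norm. Sup. 4 (1971).
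\bibitem[NW]{NW} M. Nieper-Wi{\ss}kirchen, \emph{Hirzebruch--Riemann--Roch formulae on irreducible symplectic K\"ahler manifolds}, J. Algebraic Geom. 12 (2003).
\bibitem[Ob1]{Ob1} G. Oberdieck, \emph{Gromov--Witten theory and Noether--Lefschetz theory for holomorphic-symplectic varieties}, Forum Math. Sigma 10 (2022).
\bibitem[Ob2]{Ob2} G. Oberdieck, \emph{Multiple cover formulas for K3 geometries, wall-crossing, and Quot schemes}, Geom. Topol. 28 (2024).
\bibitem[OP1]{OP1} G. Oberdieck and R. Pandharipande, \emph{Curve counting on $K3\times E$, the Igusa cusp form $\chi_{10}$, and descendent integration}, Progr. Math. 315 (2016).
\bibitem[OP2]{OP2} G. Oberdieck and R. Pandharipande, \emph{The multiple cover formula for K3 and abelian surfaces}, preprint, 2026.
\bibitem[OT]{OT} J. Oh and R. Thomas, \emph{Counting sheaves on Calabi--Yau 4-folds, I}, Duke Math. J. 172 (2023).
\bibitem[PT]{PT} R. Pandharipande and R. Thomas, \emph{The Katz--Klemm--Vafa conjecture for K3 surfaces}, Forum Math. Pi 4 (2016).
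\bibitem[PV]{PV} A. Polishchuk and A. Vaintrob, \emph{Algebraic construction of Witten's top Chern class}, Contemp. Math. 276 (2001).
\bibitem[PR]{PR} G. Prasad and M. S. Raghunathan, \emph{On the congruence subgroup problem: determination of the ``metaplectic kernel''}, Invent. Math. 71 (1983).
\bibitem[Rag]{Rag} M. S. Raghunathan, \emph{On the congruence subgroup problem}, Publ. Math. IH\'ES 46 (1976); \emph{II}, Invent. Math. 85 (1986).
\bibitem[Ray]{Ray} M. Raynaud, \emph{Sections des fibr\'es vectoriels sur une courbe}, Bull. Soc. Math. France 110 (1982).
\bibitem[Sol]{Sol} A. Soldatenkov, \emph{Limit mixed Hodge structures of hyperk\"ahler manifolds}, Mosc. Math. J. 20 (2020).
\bibitem[Ter]{Ter} U. Terstiege, \emph{On the regularity of special difference divisors}, C. R. Math. Acad. Sci. Paris 351 (2013).
\bibitem[Ver]{Ver} M. Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. 162 (2013); erratum, 169 (2020).
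\end{thebibliography}

\end{document}
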